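\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,tabularx}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Ne}{N_{\mathrm e}}
\newcommand{\Ni}{N_{\mathrm i}}
\newcommand{\G}{\mathcal G}
\newcommand{\ee}{\mathfrak e}
\newcommand{\nn}{\mathfrak n}
\newcommand{\one}{\mathbf 1}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\numberwithin{equation}{section}
\title[Fill-ins of thin products of spheres]{Sharp total mean curvature bounds\\for fill-ins of thin products of spheres}
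\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Consider a product of two round spheres, of total dimension at least
three, with sufficiently unequal radii. We determine the largest total
mean curvature of its mean convex spin fill-ins with nonnegative scalar
curvature. The maximizer is unique and Ricci flat. In particular, York's
prediction for gravity in a cavity holds at high and low temperature
among all such fill-ins, with no symmetry assumption: the maximizers are
the large Euclidean Schwarzschild black hole and flat space,
respectively.
\end{abstract}
\maketitle

\section{Introduction}

A fill-in of a closed Riemannian manifold $(\Sigma,\gamma)$ is a smooth,
compact, connected Riemannian manifold $(M^n,g)$ whose entire boundary is
isometric to $(\Sigma,\gamma)$. The total mean curvature problem asks for
the supremum of $\int_\Sigma H_g$ over fill-ins with $R_g\ge0$ and
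$H_g>0$, and for the fill-ins that attain it.

Shi--Tam \cite{ST} solved this problem for convex hypersurfaces of
Euclidean space, where the enclosed domain is the maximizer.
Eichmair--Miao--Wang \cite{EMW} enlarged the class of Euclidean
hypersurfaces, and Mantoulidis--Miao \cite{MM} used the supremum to
define a quasi-local mass. Gromov \cite{Gromov} conjectured that it is
always finite. This is now known through the work of Shi--Wang--Wei
\cite{SWW}, B\"ar \cite{Baer}, Frenck--Hanke--Hirsch \cite{FHH}, and
Wang--Wei \cite{WW}. Brendle--Hung \cite{BH} and Wang \cite{Wang}
obtained systolic bounds for fill-ins of tori. These results do not
determine the supremum for products of spheres of dimension at least
three, which are neither tori nor Euclidean hypersurfaces.

For $\Sph^1\times\Sph^2$ there is a prediction from black hole
thermodynamics. Gibbons--Hawking--Perry \cite{GHP} proposed to study the
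Euclidean gravitational action on scalar flat metrics, where it equals
$-\frac1{8\pi}\int_\Sigma H$. York \cite{York} found its static,
spherically symmetric critical points when the sphere has radius $r$ and
the circle has length $\beta$, the inverse temperature. They are flat
$\Sph^1\times B^3$ and, for small $\beta/r$, two Schwarzschild metrics on
$B^2\times\Sph^2$. The larger black hole has the least action of the
three at high temperature, and flat space does at low temperature. This
is the cavity version of the Hawking--Page transition \cite{HP}; see
\cite{AG} for higher dimensions. The thermodynamic interpretation
presupposes that no other metric has smaller action. The evidence comes
from symmetric reductions \cite{WY} and from the second variation
\cite{Allen,GR}. Related positive action conjectures are formulated in
\cite{CMW}. We prove the prediction in both temperature regimes for all
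mean convex spin fill-ins.

\subsection{Main results}

Mean curvature is the trace of the second fundamental form for the
outward normal. Let $\sigma_p$ be the unit round metric on $\Sph^p$. For
$p,q\ge1$, the manifold $\R^{p+1}\times\Sph^q$ carries a complete Ricci
flat metric
\begin{equation}\label{eq:model}
 g_0=ds^2+\gamma_s,\qquad \gamma_s=a(s)^2\sigma_p+b(s)^2\sigma_q,
 \qquad a=s+O(s^3),\quad b=1+O(s^2).
\end{equation}
It is flat if $q=1$, it is the Euclidean Schwarzschild metric if $p=1$
and $q\ge2$, and it is due to B\"ohm \cite{Bohm} if $p,q\ge2$. Let $T_s$
be the closed tube of radius $s$ about $\{0\}\times\Sph^q$. Its boundary
$\Sigma_s$ has constant mean curvature $H_0(s)$. Up to scale, every
product of two round spheres with sufficiently unequal radii is some
$\Sigma_s$ with $s$ small.

\begin{theorem}\label{thm:main}
Let $p,q\ge1$ and $p+q\ge3$. There is $s_\sharp(p,q)>0$ such that, for
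$0<s\le s_\sharp$, every spin fill-in $(M,g)$ of $(\Sigma_s,\gamma_s)$
with $R_g\ge0$ and $H_g>0$ satisfies
\[
 \int_{\Sigma_s}H_g\,dA\le H_0(s)\,|\Sigma_s|.
\]
Equality holds if and only if $(M,g)$ is isometric to $(T_s,g_0)$.
\end{theorem}

\begin{corollary}[York's formula]\label{cor:york}
Let $q\ge2$, and let $\Sigma$ be the product of a circle of length
$\beta$ and a round $q$-sphere of radius $r$. If $\beta/r$ is
sufficiently small or sufficiently large, the maximum of $\int_\Sigma H_g$
over spin fill-ins with $R_g\ge0$ and $H_g>0$ is
\begin{equation}\label{eq:york}
 |\Sph^q|\max_{0\le h\le r}
 \left(q\beta r^{q-1}\sqrt{1-(h/r)^{q-1}}+2\pi h^q\right).
\end{equation}
The unique maximizer is the large Schwarzschild black hole in the first
case and flat $\Sph^1\times B^{q+1}$ in the second. In particular, for
fixed $r$ the supremum is not a real analytic function of $\beta$.
\end{corollary}

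\begin{proof}
The interior critical points in \eqref{eq:york} solve
$(q-1)\beta=4\pi h\sqrt{1-(h/r)^{q-1}}$. This is the condition that the
Schwarzschild fill-in of horizon radius $h$ be smooth, and its total mean
curvature is then $|\Sph^q|$ times the expression in parentheses. For
small $\beta/r$ the maximum is attained at the root close to $r$, and
Theorem~\ref{thm:main} applies with $p=1$. For large $\beta/r$ it is
attained at $h=0$, and the theorem applies with the factors interchanged.
The supremum is therefore proportional to $\beta$ for large $\beta$, but
has a positive limit as $\beta\to0$.
\end{proof}

The main step is a pointwise rigidity theorem, which needs no spin
structure.

\begin{theorem}[Thin tube rigidity]\label{thm:tube}
Let $(W^n,g_0)$, $n\ge3$, be complete, connected, and Ricci flat. Let
$X\subset W$ be a compact connected submanifold without boundary, of
codimension at least two, and suppose that a neighborhood of $X$ embeds
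smoothly in $\R^n$. Let $T_s$ be the tube of radius $s$ about $X$. If $s$
is sufficiently small, every orientable fill-in of $\partial T_s$ with
$R_g\ge0$ and $H_g\ge H_{g_0}$ is isometric to $T_s$.
\end{theorem}

The closest earlier result is the theorem of Zhang--Zhao \cite{ZZ} that
small spherical caps are rigid among all oriented fill-ins. We use their
idea of combining the mass stability estimates of Wang--Zhang \cite{WZ}
with an exact cancellation of first order terms, so that the errors are
linear in the mass and can be absorbed. Our tubes do not have small
diameter, and their metrics need not be conformally flat. For nearby
metrics on small balls in static spaces, see Qing--Yuan \cite{QY}.

\begin{remark}
The threshold in Theorem~\ref{thm:main} is not explicit. We do not prove
\eqref{eq:york} at intermediate temperatures, so we do not locate the
transition. The spin assumption enters only in Lemma~\ref{lem:converge}.
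\end{remark}

\subsection{Proof strategy}

Identify a neighborhood of $X$ with an open subset of $\R^n$ on which
$g_0$ is uniformly $\varepsilon$-close to the Euclidean metric, and
replace a thin tube by the fill-in. Suppose that part of the resulting
manifold has approximate coordinates in which its metric differs from
$g_0$ by an error of energy $E$. We use these coordinates to subtract the
difference between $g_0$ and the Euclidean metric. The new metric
$\widehat g$ is exactly Euclidean outside a compact set. Both models are
critical for the total scalar curvature, so the change in scalar
curvature is a divergence plus a term with integral $O(\varepsilon E)$.

A conformal change of $\widehat g$ then has mass $O(\varepsilon E)$. The
Wang--Zhang estimates give new coordinates, whose energy is at most
$E/2$. Iteration drives the error to zero, and the positive mass theorem
leaves no room for positive scalar curvature. We never need the
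coordinates to be injective. This proves Theorem~\ref{thm:tube}.

For Theorem~\ref{thm:main}, we extend the fill-in by a scalar flat collar
up to a fixed radius. Spinorial inequalities prevent the mean curvature
from concentrating and force it to approach $H_0$. We then choose the
collar so that the gain in total mean curvature exceeds any prescribed
multiple of the variance that remains. For $p=1$ this requires a shift
vector field acting over many scales. Such a collar is excluded by the
obstruction behind Theorem~\ref{thm:tube}.

\subsection{Notation and organization}

The Euclidean coordinate on $\R^n$ is $z$, the Euclidean metric is
$\delta$, and $[v]:=\min\{|v|,1\}$. For an $\R^n$-valued one-form
$\omega$, we write $g^{-1}(\omega,\omega)$ for its Gram matrix. A coframe
$\theta$ defines the metric $g_\theta:=\sum_i\theta^i\otimes\theta^i$. A
\emph{test function} $\phi$ is smooth and equal to a constant
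$\phi_\infty$ outside a compact set. The letter $C$ denotes constants
depending only on $n$. We use the following metrics.
\begin{center}
\small
\begin{tabularx}{\textwidth}{@{}lX@{}}
\toprule
Metric & Role\\
\midrule
$g$ & The given metric on the fill-in.\\
$g_0$ & The Ricci flat model.\\
$G$ & The metric obtained by inserting the fill-in into the model.\\
$\widehat g$ & The transplant of $G$; Euclidean outside a thin tube.\\
\bottomrule
\end{tabularx}
\end{center}

Section~\ref{sec:inputs} collects the analytic inputs.
Sections~\ref{sec:transplant} and~\ref{sec:improve} prove the main
obstruction, and Section~\ref{sec:tube} deduces Theorem~\ref{thm:tube}.
Section~\ref{sec:collar} constructs the collar.
Section~\ref{sec:final} completes the proof of Theorem~\ref{thm:main}.

\section{Analytic inputs}\label{sec:inputs}

In the first two subsections, $N^n$, $n\ge3$, is a connected oriented
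manifold without boundary that agrees with $\R^n$ outside compact sets.

\subsection{Coordinates from small mass}

We use the positive mass theorem in all dimensions \cite{BW,KWW} and the
estimates of Wang--Zhang \cite[Theorem~3.1, Proposition~7.1, and
(7.7)]{WZ}, in the form recorded in \cite[Section~4.1]{ZZ}. The latter
estimates extend work of Dong--Song \cite{DS} in dimension three.

\begin{theorem}\label{thm:WZ}
Let $g'$ be a smooth metric on $N$ with $R_{g'}\ge0$. Suppose that
$g'=u^{4/(n-2)}\delta$ near infinity, where $u$ is harmonic and tends to
one. Then the ADM mass $m$ is nonnegative. Moreover, there are smooth
maps $x:N\to\R^n$ and $Q:N\to[0,\infty)$ such that
$Q\ge|g'^{-1}(dx,dx)-I|^2$, both $Q$ and $dx-dz$ tend to zero at
infinity, and
\[
 \int_{\{Q<6\tau\}}\bigl(|\nabla dx|^2+\tau^{-1}|dQ|^2\bigr)\,dV_{g'}
 \le Cm\qquad\text{for }0<\tau<\tau_0(n).
\]
\end{theorem}

As in \cite[Section~4.1]{ZZ}, a conformal factor can be included in the
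function $Q$.

\begin{lemma}\label{lem:coordinates}
Let $\widehat g$ be a smooth metric on $N$, Euclidean near infinity.
Suppose that, for some $\Delta\in\R$ and all test functions,
\begin{equation}\label{eq:form}
 \int_N\Bigl(\tfrac{4(n-1)}{n-2}|d\phi|^2+R_{\widehat g}\phi^2\Bigr)
 dV_{\widehat g}\ge\int_N|d\phi|^2\,dV_{\widehat g}-\Delta\phi_\infty^2.
\end{equation}
Then $\Delta\ge0$. There are smooth maps $x:N\to\R^n$ and
$\sigma:N\to[0,\infty)$, with $\sigma\to0$ and $dx-dz\to0$ at infinity,
such that
\[
 |\widehat g^{-1}(dx,dx)-I|\le\tfrac1{100}\ \text{ on }\{\sigma<6\},
 \qquad
 \int_{\{\sigma<6\}}\bigl(|\nabla dx|^2+|d\sigma|^2\bigr)dV_{\widehat g}
 \le C\Delta.
\]
\end{lemma}

\begin{proof}
The left side of \eqref{eq:form} is coercive on functions with
$\phi_\infty=0$. It therefore has a minimizer $u$ with limit one at
infinity, and $u$ is smooth and positive. The metric
$g'=u^{4/(n-2)}\widehat g$ is scalar flat. Integration by parts shows
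that the minimum is $-2(n-1)|\Sph^{n-1}|m$, where $m$ is the mass of
$g'$. Thus
\[
 \int_N|du|^2+2(n-1)|\Sph^{n-1}|m\le\Delta.
\]
Apply Theorem~\ref{thm:WZ}, and put $\sigma:=(Q+(u-1)^2)/\tau$ for a
small $\tau=\tau(n)$. On $\{\sigma<6\}$ the two metrics are comparable,
and the two Hessians of $x$ differ by at most $C|du|$.
\end{proof}

\subsection{Form bounds for densities}

Fix a metric on $N$ that is Euclidean near infinity. For a function
$e\ge0$, let $\|e\|_*$ be the least constant such that
$\int e\psi^2\le\|e\|_*\int|d\psi|^2$ for all $\psi\in C_c^\infty(N)$.
Every test function satisfies
\begin{equation}\label{eq:twonorms}
 \int_Ne\phi^2\le2\phi_\infty^2\int_Ne+2\|e\|_*\int_N|d\phi|^2.
\end{equation}

\begin{lemma}\label{lem:potential}
If $0\le e\in C_c^\infty(N)$, there is a smooth function $0<w\le1$,
tending to one at infinity, with
\[
 \int_N(|dw|^2+ew^2)\le\int_Ne,\qquad\bigl\||dw|^2+ew^2\bigr\|_*\le4.
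\]
\end{lemma}

\begin{proof}
Minimize the first integral and compare with the constant one. The
minimizer solves $\dv\nabla w=ew$, and $0<w\le1$ by the maximum
principle. Testing the equation with $w\psi^2$ gives
\[
 \int(|dw|^2+ew^2)\psi^2=-2\int w\psi\langle dw,d\psi\rangle
 \le\tfrac12\int|dw|^2\psi^2+2\int|d\psi|^2.\qedhere
\]
\end{proof}

\subsection{Two spinorial boundary inequalities}

The first inequality below is due to Hijazi--Montiel \cite{HM}. The
second follows from the same computation; compare B\"ar \cite{Baer}.

\begin{lemma}\label{lem:spin}
Let $(M,g)$ be a spin fill-in of $\Sigma$ with $R_g\ge0$ and $H>0$. Let
$\mathcal D$ be the Dirac operator of $\Sigma$ on the restricted spinor
bundle. Every section $\varphi$ of this bundle satisfies
\[
 \int_\Sigma H|\varphi|^2\le4\int_\Sigma\frac{|\mathcal D\varphi|^2}H,
 \qquad
 \int_\Sigma H|\varphi|^2\le4\|\mathcal D\varphi\|_2\|\varphi\|_2.
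\]
\end{lemma}

\begin{proof}
Let $\nu$ be the unit normal. The operator $\mathcal D$ interchanges the
two orthogonal eigenbundles of Clifford multiplication by $i\nu$. It is
thus enough to treat a section $\varphi$ of one eigenbundle. There is a
harmonic spinor on $M$ with boundary value $\varphi+\varphi'$, where
$\varphi'$ lies in the other eigenbundle \cite{HM}. Green's formula gives
$\|\varphi'\|_2=\|\varphi\|_2$, and the integrated Lichnerowicz formula
gives
\[
 \int_\Sigma H(|\varphi|^2+|\varphi'|^2)
 \le4\int_\Sigma|\mathcal D\varphi||\varphi'|.
\]
Now apply Young's inequality and the Cauchy--Schwarz inequality,
respectively.
\end{proof}

\section{Transplanting the metric to Euclidean space}\label{sec:transplant}

\subsection{The setting and the obstruction}\label{sec:setting}

Let $\varepsilon=\varepsilon(n)>0$ be small. No constant $C$ below
depends on its choice. Let $X\subset\R^n$ be a compact submanifold
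without boundary, of codimension $c\ge2$, and let $U$ be a neighborhood
of $X$ contained in a ball $B_\rho$. Let $A$ be a smooth symmetric matrix
field on $\R^n$ such that
\[
 |A-I|\le\varepsilon,\qquad A=I\text{ outside }B_\rho,\qquad
 g_0:=g_{A\,dz}\text{ is Ricci flat on }U.
\]
Put $\varrho:=\operatorname{dist}(z,X)$. For large $L$, consider the tube
$\Omega:=\{\varrho<\exp(-e^{5L})\}$. A \emph{replacement} is a smooth
connected oriented Riemannian manifold $(N,G)$, obtained by attaching a
compact manifold $\Ni$ to $\Ne:=\R^n\setminus\Omega$ along their
boundaries, with $G=g_0$ on $\Ne$.

\begin{proposition}\label{prop:obstruction}
If $L$ is sufficiently large, there are no replacement $(N,G)$ and
constant $\kappa>0$ such that all test functions satisfy
\begin{equation}\label{eq:positive}
 \int_N|d\phi|^2\,dV_G+\int_{\Ni}R_G\phi^2\,dV_G\ge\kappa\phi_\infty^2.
\end{equation}
\end{proposition}

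The proof occupies this section and the next, where we assume
\eqref{eq:positive}. Constants $K$ may depend on $X$, $U$, $A$, and
$\varepsilon$. They do not depend on $L$, on the replacement, or on the
framings defined below. We write $o(1)$ for a quantity tending to zero as
$L\to\infty$, uniformly in the replacement and the framing.

Define $t:=5-L^{-1}\log\log(1/\varrho)$ on the shell where this number
lies in $[0,4]$. Extend $t$ by zero on $\Ni$ and by four outside the
shell, and put $\mu:=|dt|^2$. For large $L$ the shell lies in $U$, and
\begin{equation}\label{eq:hardy}
 \mu\ge1\text{ on }\{0<t<4\},\qquad\int_N\mu=o(1),\qquad
 \int_{\Ne}\mu\psi^2\le o(1)\int_{\Ne}|d\psi|^2
\end{equation}
for all locally Lipschitz $\psi$ on $\Ne$ tending to zero at infinity.
Indeed, $\mu$ is comparable to $(L\varrho\log\varrho)^{-2}$ on the shell,
which gives the first two assertions. If $\psi(\varrho_0)=0$ and
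$\varrho_0<1$, integration by parts against
$\varrho^{c-2}/|\log\varrho|$ gives
\[
 \int_{\varrho_1}^{\varrho_0}
 \frac{\psi^2\varrho^{c-3}}{\log^2\varrho}\,d\varrho
 \le4\int_{\varrho_1}^{\varrho_0}(\psi')^2\varrho^{c-1}\,d\varrho,
\]
with no condition at $\varrho_1$. Apply this along normal rays in a fixed
tube, after cutting off near its boundary. The Sobolev inequality on a
fixed exterior domain controls the cutoff error. This proves the last
assertion.

\subsection{Framings}

A \emph{framing} consists of a smooth function $\chi:N\to[0,1]$, together
with a smooth $\R^n$-valued map $y$ and a smooth coframe $\alpha$ defined
near $\operatorname{supp}\chi$, such that
\[
 \theta:=A(y)\alpha\ \text{ is $G$-orthonormal},\qquad
 (\chi,y,\alpha)=(1,z,dz)\ \text{ on }\{t\ge3\}.
\]
Put $\xi:=dy-\alpha$. Where $\xi$ vanishes, $y$ is a local isometry to
the model. On $\{\chi>0\}$ define
\begin{align*}
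 e&:=|d\alpha|^2+|d\chi|^2,\\
 f&:=|\xi|^2+\one_{\{\chi<1\}}+\one_{\{y\notin U,\ t<3\}}
       +\one_{\Ne}\bigl(|\alpha-dz|^2+[y-z]^2\bigr).
\end{align*}
On $\{\chi=0\}$ put $e:=0$ and $f:=\one_{\Ne}$. The \emph{transplanted
metric} is
\[
 \widehat g:=g_{\widehat\theta},\qquad
 \widehat\theta:=\chi\alpha+(1-\chi)\theta,
\]
extended by $G$ where $\chi=0$. It is smooth, it is Euclidean on
$\{t\ge3\}$, and $|\widehat g-G|\le C\varepsilon$. From now until the end
of Section~\ref{sec:improve}, $\nabla$ is its Levi-Civita connection.

\subsection{The scalar curvature identity}

\begin{lemma}\label{lem:identity}
On $\{t<4\}$ one has
\[
 R_{\widehat g}\,dV_{\widehat g}=R_G\,dV_G+d\Upsilon+\Theta\,dV_G,
\]
where $\Upsilon$ is a smooth $(n-1)$-form and
\[
 |\Upsilon|^2\le C\varepsilon^2e+Kf,\qquad|\Theta|\le C\varepsilon e+Kf.
\]
In particular, $\Upsilon$ and $\Theta$ vanish for $t>3$.
\end{lemma}

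\begin{proof}
For an orthonormal frame $E_i$ dual to a coframe $\vartheta$,
\[
 R=\sum_i\bigl((\dv E_i)^2-\operatorname{tr}(\nabla E_i\circ\nabla E_i)\bigr)
    -2\dv\sum_i(\dv E_i)E_i,
\]
with all operators taken in $g_\vartheta$. Thus
$R\,dV=\mathcal L(\vartheta)+d\mathcal B(\vartheta)$, where $\mathcal L$
is quadratic and $\mathcal B$ is linear in the components of
$d\vartheta$. Our three coframes induce the same orientation, which we
use in the following local calculation.

Substitute $d\theta=A(y)\,d\alpha+DA(y)(\alpha+\xi)\wedge\alpha$. There
is an $(n-1)$-form $\Pi_0$, built from $\alpha$ with coefficients
depending only on $y$, such that
\begin{equation}\label{eq:Bdifference}
 |\mathcal B(\theta)-\mathcal B(\alpha)-\Pi_0|
 \le C\varepsilon|d\alpha|+K|\xi|.
\end{equation}
Write $\equiv$ for equality up to an error bounded by
$C\varepsilon|d\alpha|^2+K|\xi|^2$. Products $K|d\alpha||\xi|$ are such
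errors. The form $\mathcal L(\theta)-\mathcal L(\alpha)+d\Pi_0$ is then
$\equiv$ an affine expression in $(d\alpha,\xi)$ with coefficients
depending only on $y$. Its term linear in $d\alpha$ can be written
$\sum_id\alpha^i\wedge\Xi_i$, where the $(n-2)$-forms $\Xi_i$ are again
built from $\alpha$ and functions of $y$. Since $d\alpha=-d\xi$,
\[
 d\alpha^i\wedge\Xi_i=-d(\xi^i\wedge\Xi_i)-\xi^i\wedge d\Xi_i.
\]
With $\Pi:=\Pi_0+\sum_i\xi^i\wedge\Xi_i$, we obtain
\begin{equation}\label{eq:Ldifference}
 \mathcal L(\theta)-\mathcal L(\alpha)+d\Pi
 \equiv\bigl(c_0(y)+c_1(y)\cdot\xi\bigr)\,dV_{g_\alpha}.
\end{equation}
The coefficients $c_0,c_1$ depend only on $A$, and the formula holds for
every pair $(y,\alpha)$. Its left side equals
\[
 R_{g_\theta}dV_{g_\theta}-R_{g_\alpha}dV_{g_\alpha}
 -d\bigl(\mathcal B(\theta)-\mathcal B(\alpha)-\Pi\bigr).
\]

We claim that $c_0$ and $c_1$ vanish on $U$. The choice
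$(y,\alpha)=(z,dz)$ gives $c_0=0$, because $R_{g_0}=0$. Next take $y=z$
and $\alpha=dz-\lambda\xi_0$, with $\xi_0$ compactly supported in $U$,
and integrate over $U$. The exact term has a compactly supported
primitive by \eqref{eq:Bdifference}. Both total scalar curvatures are
$O(\lambda^2)$, since $g_0$ and $\delta$ are Ricci flat. Hence
$\int c_1\cdot\xi_0=0$ for all $\xi_0$, which proves the claim.

Now define
\[
 \Upsilon:=\mathcal B(\widehat\theta)-\mathcal B(\theta)+\chi\Pi,\qquad
 \Theta\,dV_G:=\mathcal L(\widehat\theta)-\mathcal L(\theta)-d(\chi\Pi).
\]
The asserted identity holds, and both forms vanish where $\chi=0$. At a
point with $\chi=1$ and $y\in U$ we have $d\chi=0$, and the bounds follow
from \eqref{eq:Bdifference} and \eqref{eq:Ldifference}. At every other
point of $\{\chi>0,\ t<4\}$ we have $f\ge1+|\xi|^2$, so
$|dy|\le C\sqrt f$. There direct differentiation gives
\[
 |\Upsilon|\le C\varepsilon\sqrt e+K\sqrt f,\qquad
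 |\Theta|\le C\varepsilon e+K\sqrt f\,(\sqrt e+\sqrt f),
\]
which suffices.
\end{proof}

\subsection{Comparing Gram matrices}

The next lemma passes between coordinates adapted to $\widehat g$ and
coordinates adapted to $G$.

\begin{lemma}\label{lem:gram}
On an open subset of $N$, let $v$ be a smooth $\R^n$-valued map and let
$\omega$ be a smooth $\R^n$-valued one-form with $|\omega|\le C$. Put
\begin{gather*}
 D:=G^{-1}(\omega,\omega)-A(v)^{-2},\qquad
 \widehat D:=\widehat g^{-1}(\omega,\omega)-I,\\
 r:=(1-\chi)+\chi|\omega-\widehat\theta|+\chi[v-y].
\end{gather*}
Then $|D-\widehat D|\le Kr$ and
\begin{equation}\label{eq:gram}
 |d(D-\widehat D)|^2\le C\varepsilon^2(|\nabla\omega|^2+e)
       +K(r^2+|dv-\omega|^2+f).
\end{equation}
Moreover,
\begin{equation}\label{eq:hessz}
 |\nabla dz|^2\le C\varepsilon^2e+Kf\qquad\text{on }\Ne.
\end{equation}
\end{lemma}

\begin{proof}
Put $J:=A^{-2}-I$. Where $\chi=0$, the matrix $D-\widehat D$ agrees with
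$-J(v)$ to first order and $r=1$, so both estimates hold. Where
$\chi>0$, write $\omega=F\widehat\theta$ and $\widehat\theta=B\theta$,
with $B=I+\chi(A(y)^{-1}-I)$. Then
\[
 D-\widehat D=F(B^2-I)F^T-J(v),
\]
which gives the first estimate. The connection forms of $\widehat\theta$
are bounded by $C|d\widehat\theta|$, so
\begin{equation}\label{eq:dF}
 |dF|^2\le C(|\nabla\omega|^2+e)+Kf.
\end{equation}
On differentiating $D-\widehat D$, the terms containing $dF$ or $d\chi$
carry a factor $O(\varepsilon)$. Where $\chi=1$, the remaining terms are
$F\,d(J\circ y)F^T-d(J\circ v)$, which is at most
$K(r+|\xi|+|dv-\omega|)$. Where $0<\chi<1$, they are at most
$K(|dy|+|dv|)$, and $f\ge1+|\xi|^2$. This proves \eqref{eq:gram}.

For $(v,\omega)=(z,dz)$ on $\Ne$ we have $D=0$ and $r^2\le Cf$. The
formula for the Christoffel symbols gives
$|\nabla dz|\le C|d\widehat D|$. Insert this in \eqref{eq:gram} and
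absorb $C\varepsilon^2|\nabla dz|^2$ to obtain \eqref{eq:hessz}.
\end{proof}

\subsection{The mass estimate}

Fix $\Lambda\ge1$ so that $\varepsilon^2\Lambda$ exceeds the constants
$K$ in Lemmas~\ref{lem:identity} and~\ref{lem:gram}. Later constants $K$
may depend on $\Lambda$. The \emph{energy} of a framing is
\[
 E:=\int_N\ee,\qquad\ee:=e+\Lambda f.
\]
Call the framing \emph{admissible} if $\|\ee\|_*\le C_0$. The constant
$C_0(n)\ge1$ is fixed in Section~\ref{sec:cutoff}, independently of
$\varepsilon$.

\begin{lemma}\label{lem:budget}
For an admissible framing, $\widehat g$ satisfies \eqref{eq:form} with
$\Delta=C\varepsilon E-\kappa$. In particular, $\kappa\le C\varepsilon E$.
\end{lemma}

\begin{proof}
We have $|\Upsilon|^2\le C\varepsilon^2\ee$ and
$|\Theta|\le C\varepsilon\ee$. Also, $R_G=0$ on $\{0<t<4\}$ and
$R_{\widehat g}=0$ on $\{t\ge3\}$. Multiply the identity of
Lemma~\ref{lem:identity} by $\phi^2$ and integrate by parts:
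\[
 \int_NR_{\widehat g}\phi^2\,dV_{\widehat g}
 \ge\int_{\Ni}R_G\phi^2\,dV_G
    -C\varepsilon\int_N(|d\phi|^2+\ee\phi^2).
\]
By \eqref{eq:positive} and \eqref{eq:twonorms}, the right side is at
least
\[
 (\kappa-C\varepsilon E)\phi_\infty^2
 -(1+CC_0\varepsilon)\int_N|d\phi|_{\widehat g}^2\,dV_{\widehat g}.
\]
Since $4(n-1)/(n-2)>4$, this gives \eqref{eq:form} for small
$\varepsilon$. Lemma~\ref{lem:coordinates} gives $\Delta\ge0$.
\end{proof}

\section{Improving the framing}\label{sec:improve}

To obtain a first framing, take $(y,\alpha)=(z,dz)$, and let $\chi$ be a
function of $t$ that increases from zero to one on $[2,3]$. Then
$\ee\le K\mu$. By \eqref{eq:hardy}, this framing is admissible and has
energy $E_0=o(1)$.

\begin{proposition}\label{prop:improve}
Let $L$ be sufficiently large. If there is an admissible framing of
energy $E\le E_0$, there is an admissible framing of energy at most
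$E/2$.
\end{proposition}

Iterating this statement contradicts $0<\kappa\le C\varepsilon E$. It
therefore proves Proposition~\ref{prop:obstruction}.

\subsection{The lower order terms}

Fix an admissible framing with $E\le E_0$, and let $x$ and $\sigma$ be
given by Lemmas~\ref{lem:budget} and~\ref{lem:coordinates}. With
$\G_j:=\{\sigma<j\}$, we have
\begin{equation}\label{eq:newenergy}
 \int_{\G_6}\bigl(|\nabla dx|^2+|d\sigma|^2\bigr)\le C\varepsilon E.
\end{equation}
On $\G_6$ the map $x$ is a local diffeomorphism, and $x^*\delta$ is
comparable to $G$. Regard $x$ as a minimal immersion into a hyperplane of
$\R^{n+1}$. The Michael--Simon inequality \cite{MS}, which does not
require injectivity, gives
\begin{equation}\label{eq:sobolev}
 \|\psi\|_{2n/(n-2)}\le C\|d\psi\|_2
\end{equation}
for Lipschitz $\psi$ with compact support in $\G_6$. Apply this to a
product of cutoffs in $\sigma$ and $t$. By \eqref{eq:hardy} and
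\eqref{eq:newenergy},
\begin{equation}\label{eq:volume}
 \Vol(\G_5\cap\{t<4\})=o(1).
\end{equation}

Let $N_\rho:=N\setminus\{|z|>2\rho\}$. We shall repeatedly use the
following consequence. Suppose that $j\le5$, and that $\psi$ is locally
Lipschitz on $\G_{j+1}$, tends to zero at infinity, and satisfies
$|\psi|\le K$ and $\int_{\G_{j+1}}|d\psi|^2\le KE$. Then
\begin{equation}\label{eq:principle}
 \int_{\G_j\cap N_\rho}\psi^2\le KE,\qquad
 \int_{\G_j\cap\{t<4\}}\psi^2\le o(1)E,\qquad
 \int_{\G_j}\mu\psi^2\le o(1)E.
\end{equation}
To see this, multiply $\psi$ by a cutoff in $\sigma$. The product
$\psi_1$ still has Dirichlet energy at most $KE$. The first two bounds
follow from \eqref{eq:sobolev}, applied to $(|\psi_1|-\lambda)_+$ with
$\lambda\downarrow0$, from H\"older's inequality, and from
\eqref{eq:volume}. The third follows from \eqref{eq:hardy}, and for it
$\psi$ need only be defined on $\G_{j+1}\cap\Ne$.

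\begin{lemma}\label{lem:lower}
After adding a constant vector to $x$, the function
\begin{align*}
 \nn:={}&|\widehat g^{-1}(dx,dx)-I|^2+(1-\chi)^2
      +\chi^2|dx-\widehat\theta|^2+\mu|dx-dz|^2\\
     &+\chi^2[x-y]^2+\mu[x-z]^2+\one_{\{x\notin U\}}
\end{align*}
satisfies $\int_{\G_2\cap\{t<4\}}\nn\le o(1)E$.
\end{lemma}

\begin{proof}
For the first line, apply \eqref{eq:principle} with $j=5$ to
\[
 |\widehat g^{-1}(dx,dx)-I|,\qquad1-\chi,\qquad
 \chi|dx-\widehat\theta|_{\widehat g},\qquad|dx-dz|_{\widehat g}.
\]
The required gradient bounds follow from \eqref{eq:newenergy},
\eqref{eq:dF}, and \eqref{eq:hessz}. Since $\mu\ge1$ on the shell and
$\widehat\theta=dz$ outside it, we also obtain
\begin{equation}\label{eq:differentials}
 \int_{\G_5\cap N_\rho}
 \bigl(\chi^2|dx-dy|^2+\one_{\Ne}|dx-dz|^2\bigr)\le KE.
\end{equation}
Here we used $|\widehat\theta-dy|^2\le Cf$.

Translate $x$ so that each component of $x-z$ has median zero on the
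annulus $\mathcal A:=\{\rho<|z|<2\rho\}$. Multiply
$\min\{(x^i-z^i)_\pm,1\}$ by a cutoff in $\sigma$ that equals one on
$\G_4$ and is supported in $\G_5$. The product vanishes on half of
$\mathcal A$, so the Poincar\'e inequality and \eqref{eq:differentials}
give $\int_{\G_4\cap\mathcal A}[x-z]^2\le KE$. Now cut off $\chi[x-y]$
and $[x-z]$ across $\mathcal A$, and apply \eqref{eq:principle} with
$j=3$. This controls the next two terms of $\nn$ on $\G_3$.

For the last term, fix a closed tube $V\subset U$ about $X$, independent
of $L$. Let $h$ be harmonic on $\R^n\setminus V$, equal to one on
$\partial V$, and zero at infinity. Let $\psi$ be a product of cutoffs in
$\sigma$ and $t$, equal to one on $\G_2\cap\{t\le3\}$ and supported in
$\G_3\cap\{t<4\}$. For large $L$ we have $[x-z]\ge1/K$ on
$\{x\notin V,\ 0<t<4\}$. Hence
\[
 \int_{\{x\notin V\}}|d\psi|^2
 \le K\int_{\G_3}\bigl(|d\sigma|^2+\mu[x-z]^2\bigr)\le KE.
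\]
In the flat metric $x^*\delta$, the function $h_1:=\log h\circ x$ has
Laplacian $-|dh_1|^2$. Its outward normal derivative on the boundary of
$\{x\notin V\}$ is positive. Testing with $\psi^2$ therefore gives
\[
 \int_{\{x\notin V\}}\psi^2|dh_1|^2
 \le C\int_{\{x\notin V\}}|d\psi|^2\le KE.
\]
By Hopf's lemma, $|d\log h|\ge1/K$ on a collar of $\partial V$ contained
in $U$. Let $k$ vanish on $V$ and increase to one across this collar.
Then $k(x)\psi$ has Dirichlet energy at most $KE$, and
\eqref{eq:sobolev} yields
\[
 \Vol(\G_2\cap\{t\le3,\ x\notin U\})\le KE^{n/(n-2)}\le o(1)E.
\]
On $\{3<t<4\}$, simply use $\one_{\{x\notin U\}}\le K\mu[x-z]^2$.
\end{proof}

\subsection{The new map and coframe}

Choose smooth functions $\eta_0,\eta_1,\eta_2$ of $t$, each constant
outside one transition interval. Let $\eta_0$ increase from zero to one
on $[\frac12,1]$. Let $\eta_1$ and $\eta_2$ decrease from one to zero on
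$[1,\frac32]$ and $[2,3]$, respectively. Put
\begin{gather*}
 y':=\eta_1x+(1-\eta_1)z,\qquad\omega:=\eta_1dx+(1-\eta_1)dz,\\
 \sigma':=\sigma+\eta_0\Psi\bigl(|dx-dz|_{\widehat g}^2+|x-z|^2\bigr),
 \qquad\Psi(\lambda):=\frac{3\lambda}{10^{-4}+\lambda}.
\end{gather*}
Let $D$ and $r$ be as in Lemma~\ref{lem:gram} for the pair
$(y',\omega)$. On the open set
$\mathcal O:=\{\sigma'<2\}\cup\{t>\frac32\}$ we have $|D|<\frac14$.
Writing $A':=A(y')$, define on $\mathcal O$
\[
 \alpha':=(A')^{-1}(I+A'DA')^{-1/2}A'\omega.
\]
The matrix $I+A'DA'$ is the $G$-Gram matrix of $A'\omega$, so $A'\alpha'$
is $G$-orthonormal. For $t>\frac32$ we have $D=0$ and
$(y',\alpha')=(z,dz)$.

We estimate these objects on $\{\sigma'<2,\ t<4\}$. Since
$dy'-\omega=(x-z)d\eta_1$ and $d\omega=d\eta_1\wedge(dx-dz)$,
Lemma~\ref{lem:gram} gives
\[
 |dy'-\omega|^2+|d\omega|^2+r^2+|D|^2+\one_{\{y'\notin U\}}\le K\nn.
\]
By \eqref{eq:gram}, \eqref{eq:hessz}, and the choice of $\Lambda$,
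\[
 |\nabla\omega|^2+|dD|^2+|d\sigma'|^2
 \le C\bigl(|\nabla dx|^2+|d\sigma|^2+\varepsilon^2\ee\bigr)+K\nn.
\]
Finally, $\alpha'=\omega$ whenever $D=0$, whatever the value of $y'$.
Thus
\[
 |\alpha'-\omega|\le C|D|,\qquad
 |d\alpha'|\le C(|d\omega|+|dD|)+K|D||dy'|.
\]
Combining these estimates, we find
\begin{equation}\label{eq:newdensity}
\begin{aligned}
 &|d\alpha'|^2+|d\sigma'|^2
 +\Lambda\Bigl(|dy'-\alpha'|^2+\one_{\{y'\notin U\}}
    +\one_{\Ne}\bigl(|\alpha'-dz|^2+[y'-z]^2\bigr)\Bigr)\\
 &\qquad\le C\bigl(|\nabla dx|^2+|d\sigma|^2+\varepsilon^2\ee\bigr)+K\nn.
\end{aligned}
\end{equation}

\subsection{The new cutoff}\label{sec:cutoff}

\begin{proof}[Proof of Proposition~\ref{prop:improve}]
The left side of \eqref{eq:newdensity} is upper semicontinuous on the
compact set $\{\sigma'\le1,\ t\le\frac72\}$. By \eqref{eq:newenergy} and
Lemma~\ref{lem:lower}, it is bounded there by a function
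$0\le\ee_1\in C_c^\infty(N)$ with $\int\ee_1\le(C\varepsilon+o(1))E$.
Let $w$ be the function given by Lemma~\ref{lem:potential} for $\ee_1$,
and put
\[
 \sigma'':=\sigma'+2(1-w),\qquad
 \ee_2:=(\ee_1+|dw|^2)\one_{\{\sigma''\le1\}}.
\]
Since $w\ge\frac12$ on $\{\sigma''\le1\}$,
\begin{equation}\label{eq:e2}
 \int_N\ee_2\le(C\varepsilon+o(1))E,\qquad\|\ee_2\|_*\le16.
\end{equation}

Let $k$ be a smooth function that increases from zero to one on
$[\frac14,\frac12]$, and define $\chi':=1-\eta_2k(\sigma'')$. Its support
lies in $\{\sigma''\le\frac12\}\cup\{t\ge2\}\subset\mathcal O$. Thus
$(\chi',y',\alpha')$ is a framing, and its energy density satisfies
\begin{equation}\label{eq:eprime}
 \ee'\le C\ee_2+K\ee_3,\qquad
 \ee_3:=\bigl(\one_{\{\sigma''\le1/2,\ t\le3\}}+\mu\bigr)
        \one_{\{\sigma''\ge1/4\}}.
\end{equation}
Indeed, where $\sigma''\le\frac12$ this follows from the choice of
$\ee_1$. Where $\sigma''>\frac12$, either $\chi'=0$ or
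$(y',\alpha')=(z,dz)$, and $\ee'\le K\mu$ in both cases.

It remains to estimate $\ee_3$. The function
$\psi_0:=\min\{\sigma+2(1-w),1\}$ tends to zero at infinity and has
Dirichlet energy at most $KE$ on $N$. By \eqref{eq:hardy} and
\eqref{eq:principle}, the integral of $\ee_3$ over
$\{\psi_0\ge\frac18\}$ is at most $o(1)E$. At any other point with
$\ee_3\ne0$, we have $\sigma<\frac18$ and $\sigma'-\sigma\ge\frac18$, so
$\ee_3\le C\nn$. Hence $\int\ee_3\le o(1)E$.

Next let $\psi\in C_c^\infty(N)$. Multiply it by cutoffs in $\sigma''$
and $t$ that equal one on $\{\sigma''\le\frac12,\ t\le3\}$ and are
supported in $\{\sigma''\le1,\ t\le\frac72\}$. The product has Dirichlet
energy at most
\[
 C\int|d\psi|^2+C\int(\ee_2+\mu)\psi^2\le C\int|d\psi|^2.
\]
Equations \eqref{eq:sobolev}, \eqref{eq:volume}, and \eqref{eq:hardy} now
give $\|\ee_3\|_*=o(1)$.

By \eqref{eq:e2} and \eqref{eq:eprime}, the new framing satisfies
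\[
 \int_N\ee'\le(C\varepsilon+o(1))E,\qquad\|\ee'\|_*\le C+o(1).
\]
The last constant $C$ depends only on the cutoffs. We take $C_0$ to be
this constant plus one, then choose $\varepsilon$ small, then $\Lambda$,
and finally $L$ large. The new framing is admissible and has energy at
most $E/2$.
\end{proof}

\section{Rigidity of thin tubes}\label{sec:tube}

\subsection{Replacements with corners}

Allow $G$ to have corners along finitely many disjoint closed two-sided
hypersurfaces in the interior of $\Ni$, with matching induced metrics.
Its scalar curvature measure on $\Ni$ is
\[
 d\mathcal R=R_G\,dV_G+2(H_--H_+)\,dA.
\]
Here both mean curvatures use the normal pointing from the minus side to
the plus side.

\begin{lemma}\label{lem:corner}
For $L$ as in Proposition~\ref{prop:obstruction}, there are no
replacement with corners and constant $\kappa>0$ such that all test
functions satisfy
\begin{equation}\label{eq:cornerpositive}
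 \tfrac12\int_N|d\phi|^2+\int_{\Ni}\phi^2\,d\mathcal R
 \ge\kappa\phi_\infty^2.
\end{equation}
\end{lemma}

\begin{proof}
Miao \cite[Proposition~3.1]{Miao} mollifies $G$ in shrinking Gaussian
collars. The mollified metrics converge uniformly. In the collars, their
scalar curvature is a bounded function plus $2(H_--H_+)$ times an
approximate identity in the normal variable. By the Sobolev and trace
inequalities, the left side of \eqref{eq:cornerpositive} changes by an
arbitrarily small multiple of $\int|d\phi|^2+\phi_\infty^2$. A fine
mollification would thus satisfy \eqref{eq:positive} with constant
$\kappa/2$.
\end{proof}

\subsection{Identifying the fill-in}

\begin{proof}[Proof of Theorem~\ref{thm:tube}]
Rescale the given embedding so that it is strictly short on $X$. Finitely
many steps of Nash's construction \cite{Nash} deform $X$, through
immersions, to a smooth embedding whose induced metric is arbitrarily
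$C^0$-close to $g_0|_X$. The normal bundle is unchanged up to
isomorphism. An isometry of normal bundles and the two exponential maps
identify a neighborhood of $X$ in $W$ with an open subset of $\R^n$ on
which $g_0$ is as close to $\delta$ as we wish. After cutting off
$g_0-\delta$, we are in the setting of Section~\ref{sec:setting}. For the
models \eqref{eq:model}, one can instead use the explicit map
\[
 \R^{p+1}\times\Sph^q\ni(v,\zeta)\longmapsto
 \bigl((1+v_1)\zeta,v_2,\dots,v_{p+1}\bigr),
\]
whose differential is an isometry along $\{v=0\}$.

Fix $L$, take $s$ so small that $T_s\subset\Omega$, and replace $T_s$ by
the fill-in $M$. Then $\mathcal R\ge0$. If $\mathcal R\ne0$, the Sobolev
and trace inequalities bound $\phi_\infty^2$ by a multiple of
$\int|d\phi|^2+\int\phi^2d\mathcal R$, contrary to
Lemma~\ref{lem:corner}. Thus $R_g=0$ and $H_g=H_{g_0}$.

Consider $G+\lambda k$, where the symmetric tensor $k$ is supported in
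the interior of $M$. Its scalar curvature measure is $O(\lambda)$, with
total mass $-\lambda\int\langle\Ric_g,k\rangle+O(\lambda^2)$. Suppose
that the linear term is nonzero, and choose the sign of $\lambda$ to make
it positive. Expanding $\phi$ about $\phi_\infty$ gives
\[
 \int\phi^2\,d\mathcal R\ge|\lambda|\Bigl(c'\phi_\infty^2
       -c''\int|d\phi|^2\Bigr)
\]
for small $|\lambda|$, with $c',c''>0$ independent of $\lambda$. This
contradicts Lemma~\ref{lem:corner}, so $\Ric_g=0$. Repeat the argument
with a tangential tensor $k$ supported in a Gaussian collar of
$\partial M$. The linear term is now
$-\lambda\int_{\partial M}\langle\II_--\II_+,k\rangle$, so the second
fundamental forms agree. The equation $\Ric=0$ determines all higher
normal derivatives of the metric from these data.

Put $W_{\mathrm e}:=W\setminus T_s$. We have shown that
$W':=M\cup W_{\mathrm e}$ is smooth, complete, and Ricci flat. Both $W$
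and $W'$ are real analytic \cite{DK}. Their common open subset therefore
induces an isometry of universal covers
\cite[Chapter~VI, Corollary~6.4]{KN}. Identify these covers with one
manifold $\widetilde W$. The preimage of $W_{\mathrm e}$ under
$\widetilde W\to W$ is connected, because $X$ has codimension at least
two. The two covering maps agree on an open part of this preimage, hence
on all of it. It follows that $\widetilde W\to W'$ is invariant under the
deck group of $W$. It descends to a Riemannian covering $W\to W'$ that is
the identity on $W_{\mathrm e}$.

Any other sheet over $W_{\mathrm e}$ would lie in $T_s$. This is
impossible once $\Vol(T_s)<\Vol(W_{\mathrm e})$. The covering is thus an
isometry, and it maps $T_s$ onto $M$.
\end{proof}

\section{The quasi-spherical collar}\label{sec:collar}

We return to the models \eqref{eq:model}, with $n=p+q+1\ge4$. The scalar
curvature of $\gamma_s$ is
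\[
 R_0=\frac{p(p-1)}{a^2}+\frac{q(q-1)}{b^2}>0.
\]
We have $H_0=p/s+O(s)$. If $\II_0$ is the second fundamental form of
$\Sigma_s$, Ricci flatness gives
\begin{equation}\label{eq:gauss}
 H_0^2-|\II_0|^2=R_0,\qquad H_0'=R_0-H_0^2.
\end{equation}
Fix $\Omega$ as in Section~\ref{sec:tube}. Fix $s_*>0$ such that
$T_{s_*}\subset\Omega$ and such that $H_0$ and $H_0-b'/b$ are at least
$1/(2s)$ on $(0,s_*]$. In this section and the next, $\nabla$ and
$\Delta$ refer to $\gamma_s$. A bar denotes the mean over
$\Sph^p\times\Sph^q$, and $\|\psi\|^2:=\overline{\psi^2}$. These means do
not depend on $s$.

We argue by contradiction. Suppose that there is a sequence of spin
fill-ins $(M,g)$ of $\Sigma_{s_0}$, with $s_0\to0$, such that
\begin{equation}\label{eq:counter}
 R_g\ge0,\qquad H_g>0,\qquad\overline{H_g}\ge H_0(s_0),\qquad
 H_g\not\equiv H_0(s_0).
\end{equation}
We suppress the index. All constants below are uniform along the
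sequence.

\subsection{The collar equation}

Following Bartnik \cite{Bartnik} and Shi--Tam \cite{ST}, consider
$u^2ds^2+\gamma_s$ on $[s_0,s_*]\times\Sph^p\times\Sph^q$. Its slices
have mean curvature $H=H_0v$, where $v=1/u$. The metric is scalar flat
exactly when
\begin{equation}\label{eq:flow}
 H_0\,\partial_sv=-\Delta u+\tfrac12R_0(u-v).
\end{equation}
Solve this equation with $v(s_0)=H_g/H_0$. The maximum principle bounds
$v$ above and away from zero, so the solution exists up to $s_*$. Put
$m(s):=\int_{\Sigma_s}(H-H_0)\,dA$. By \eqref{eq:gauss},
\begin{equation}\label{eq:monotone}
 m'=\tfrac12R_0\int_{\Sigma_s}\frac{(u-1)^2}u\,dA.
\end{equation}
Thus \eqref{eq:counter} gives $m(s)>0$ for $s>s_0$.

\subsection{Excluding concentration}

Equation \eqref{eq:flow} diffuses slowly where $v$ is large, and we have
no upper bound for $H_g$. We use the fill-in itself to compensate.

\begin{lemma}\label{lem:converge}
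As $s_0\to0$, the functions $v$ converge smoothly to one on compact
subsets of $(0,s_*]\times\Sph^p\times\Sph^q$.
\end{lemma}

\begin{proof}
The union of $M$ and the collar up to $s$ is a spin fill-in of $\Sigma_s$
with one corner, where the mean curvatures match. Lemma~\ref{lem:spin}
applies to it by approximation. Indeed, Miao's mollification \cite{Miao},
followed by a conformal correction equal to one on the boundary, gives
smooth fill-ins with nonnegative scalar curvature whose boundary mean
curvatures converge uniformly.

For any spin structure on $\Sigma_s$, the restricted spinor bundle has a
unit section $\varphi_0$ with $2|\mathcal D\varphi_0|\le p/a+q/b$. Take a
tensor product of Killing spinors, using a lowest Fourier mode on a
circle factor. Put $\lambda(s):=(p/a+q/b)/H_0=1+O(s)$. For a Lipschitz
function $\psi\ge0$, the two inequalities applied to $\psi\varphi_0$ give
\begin{align}
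 \|\sqrt v\,\psi\|&\le\lambda\|\sqrt u\,\psi\|
                   +2H_0^{-1}\|\sqrt u\,\nabla\psi\|,\label{eq:spin1}\\
 \|\sqrt v\,\psi\|^2&\le
   2\bigl(\lambda\|\psi\|+2H_0^{-1}\|\nabla\psi\|\bigr)\|\psi\|.
                                                     \label{eq:spin2}
\end{align}
In particular, $\overline v\le2\lambda$.

\smallskip\noindent\emph{Decay of the excess.}
For $k>1$, put $\psi_k:=(k^{-1}-u)_+$ and $Z_k(s):=\overline{v\psi_k^2}$.
As a function of $v$, the integrand is convex and nondecreasing, with
second derivative $2v^{-3}$ on $\{v>k\}$. Hence \eqref{eq:flow} gives
\begin{equation}\label{eq:dissipation}
 H_0Z_k'\le-2\|\sqrt u\,\nabla\psi_k\|^2.
\end{equation}
On the support of $\psi_k$ we have $u\le v/k^2$. For $s$ below a
threshold depending on $k$, we have $\lambda\le(1+k)/2$, and the first
term on the right of \eqref{eq:spin1} can be absorbed. Together with
\eqref{eq:dissipation}, this gives $Z_k'\le-c_kZ_k/s$ for some $c_k>0$.
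Since $Z_k(s_0)$ is bounded and $Z_k$ is nonincreasing,
\begin{equation}\label{eq:excess}
 Z_k(s)\longrightarrow0\qquad\text{for every fixed $k>1$ and $s>0$}.
\end{equation}

\smallskip\noindent\emph{An upper bound.}
Fix $s>0$ and work on $[s/2,s]$, allowing $K$ to depend on $s$. Applying
\eqref{eq:spin2} to bump functions gives $\int_{B_r}v\,dA\le Kr^{n-2}$
for all balls in the slices. Since the slices have dimension $n-1\ge3$,
the trace inequality of Adams \cite[Theorem~7.2.2]{AH} embeds $H^1$
uniformly into $L^{2(n-2)/(n-3)}(v\,dA)$. For $2\le k\le4$, the function
$(k^{-3/2}-u^{3/2})_+$ is comparable to $\psi_k$, and its gradient has
norm $\frac32\sqrt u\,|\nabla\psi_k|$. H\"older's inequality now yields
\begin{equation}\label{eq:degiorgi}
 Z_k\le K\bigl(\|\sqrt u\,\nabla\psi_k\|^2+Z_k\bigr)
       \Bigl(\int_{\{v>k\}}v\,dA\Bigr)^{1/(n-2)}.
\end{equation}
For $i\ge0$, put $k_i:=4-2^{1-i}$, $\tau_i:=(1-2^{-i-1})s$, and
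$z_i:=Z_{k_i}(\tau_i)$. By \eqref{eq:dissipation}, some slice in
$[\tau_i,\tau_{i+1}]$ satisfies
$\|\sqrt u\,\nabla\psi_{k_{i+1}}\|^2\le K2^iz_i$. On the same slice,
$\int_{\{v>k_{i+1}\}}v\,dA\le K4^iz_i$. Thus \eqref{eq:degiorgi} gives
\[
 z_{i+1}\le K8^iz_i^{1+1/(n-2)}.
\]
Far along the sequence, $z_0$ is small by \eqref{eq:excess}, and this
recursion forces $z_i\to0$. Hence $v(s)\le4$. The maximum principle
preserves this bound at larger radii.

\smallskip\noindent\emph{Convergence.}
Equation \eqref{eq:flow} is equivalent to
$H_0\partial_su=u^2\Delta u+\frac12R_0(u-u^3)$. Since $R_0>0$, comparison
with the ordinary differential equation bounds $u$ on compact
subintervals of $(0,s_*]$, independently of the initial data. This
absorption effect is also used in \cite{WW}. The equation is therefore
uniformly parabolic there, and interior estimates bound all derivatives
of $v$. By \eqref{eq:excess}, every subsequential limit is at most one.
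Its mean is at least one because $m\ge0$, so it equals one.
\end{proof}

\subsection{Gaining total mean curvature}

When $p=1$, the quadratic gain in \eqref{eq:monotone} is too small for
the low spherical harmonics on $\Sph^q$. We increase it by slowly
expanding the part of $\Sph^q$ where $H$ is large. This uses the fact,
familiar from the drawstrings of Kazaras--Xu \cite{KX}, that the metric
along a submanifold of codimension two can be changed cheaply over many
scales.

\begin{lemma}\label{lem:gain}
Let $\Gamma>0$. Far along the sequence, there are scalar flat collars
joining $(\gamma_{s_0},H_g)$ to $(\gamma_{s_*},H_0(s_*)v_*)$ such that
$v_*\to1$ uniformly and
\[
 m_*:=\int_{\Sigma_{s_*}}H_0(v_*-1)\,dA>\Gamma\|v_*-\overline{v_*}\|^2.
\]
\end{lemma}

\begin{proof}
We fix a small radius $s_1\le s_*/4$ below. Keep the collar
\eqref{eq:flow} on $[s_0,s_1]$, and let $\epsilon$ be the $L^2$ norm of
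$v-1$ over $[s_1/2,s_1]$. By Lemma~\ref{lem:converge}, $\epsilon\to0$,
and $v-1$ solves a linear parabolic equation there with uniformly smooth
coefficients. Interior estimates and \eqref{eq:monotone} give
\begin{equation}\label{eq:start}
 \|v(s_1)-1\|_{C^3}\le K\epsilon,\qquad m(s_1)\ge\epsilon^2/K,\qquad
 m(s_1)>0.
\end{equation}
Here $K$ may depend on all parameters fixed in this proof, whereas the
constants $c>0$ below depend only on the model and $s_*$.

\smallskip\noindent\emph{The collar with a shift.}
Let $Y(s)$ be a gradient vector field on $\Sph^q$, compactly supported in
$(s_1,s_*)$ and of size $O(\epsilon)$ with all derivatives. In local
coordinates $\vartheta^i$ on the slices, consider
\[
 u^2ds^2+(\gamma_s)_{ik}(d\vartheta^i+Y^ids)(d\vartheta^k+Y^kds).
\]
Put $S:=\nabla Y$ and $j:=\dv Y/H_0$. The slices have metric $\gamma_s$
and second fundamental form $(\II_0-S)/u$. Their mean curvature is
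$H=H_0v$, where now $v=(1-j)/u$. Scalar flatness is the equation
\[
 (\partial_s-Y)H=-\Delta u+\tfrac12R_0u
       -\frac{H_0^2(1-j)^2+|\II_0-S|^2}{2u}.
\]
Start from $v(s_1)$. By smooth dependence on the data, the solution
exists up to $s_*$ for small $\epsilon$, and
$v=1+\omega+O(\epsilon^2)$ uniformly. Using \eqref{eq:gauss}, the
linearized equation is
\begin{equation}\label{eq:linear}
 H_0\,\partial_s\omega=\Delta(\omega+j)-R_0\omega+\frac{b'}bH_0j,
 \qquad\omega(s_1)=v(s_1)-1.
\end{equation}
Integrating the nonlinear equation over a slice gives
\[
 m'=\int_{\Sigma_s}\frac1u\left(\tfrac12R_0(u-1)^2
    -\Bigl(H_0-\frac{b'}b\Bigr)H_0j
    +\tfrac12\bigl((\dv Y)^2-|S|^2\bigr)\right)dA.
\]
Here $1/u=1+\omega+j+O(\epsilon^2)$ and $\overline j=0$. Bochner's
formula gives $\int|S|^2\le\int(\dv Y)^2$. Therefore
\begin{equation}\label{eq:quadratic}
 m'\ge|\Sigma_s|\left(\tfrac12R_0\|\omega+j\|^2
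    -\Bigl(H_0-\frac{b'}b\Bigr)H_0\,\overline{j(\omega+j)}\right)
    -K\epsilon^3.
\end{equation}
We shall choose $s_1$ and $Y$ so that the quadratic term, integrated over
$[s_1,s_*]$, is at least
$\Gamma\|\omega(s_*)-\overline{\omega(s_*)}\|^2$. This proves the lemma,
because $m(s_1)$ absorbs all cubic errors by \eqref{eq:start}.

\smallskip\noindent\emph{Unforced modes.}
Expand in products of spherical harmonics. Consider a mode not present in
$j$, with eigenvalue $\nu(s)$ for $-\Delta$. By \eqref{eq:linear}, its
contribution to the integral is its squared amplitude at $s_*$ multiplied
by
\[
 \Gamma_\nu:=\frac12\int_{s_1}^{s_*}R_0|\Sigma_s|
    \exp\Bigl(2\int_s^{s_*}\frac{\nu+R_0}{H_0}\Bigr)ds.
\]
If $p\ge2$, then $R_0/H_0=(p-1)/s+O(s)$ and $R_0|\Sigma_s|\ge cs^{p-2}$.
Thus $\Gamma_\nu\ge c\int_{s_1}^{s_*}s^{-p}ds$ for every mode. In this
case take $Y=0$ and $s_1$ small.

If $p=1$, then $R_0|\Sigma_s|\ge cs$. A mode that is not constant on the
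circle has $\nu\ge a^{-2}$, and hence $\Gamma_\nu\ge c\log(s_*/s_1)$. A
mode of degree greater than $\ell$ on $\Sph^q$ has
$\Gamma_\nu\ge ce^{c\ell^2}$, as one sees from the interval
$[s_*/4,s_*/2]$. Fix $\ell$ with $ce^{c\ell^2}\ge\Gamma$. For small
$s_1$, both kinds of modes then contribute enough.

\smallskip\noindent\emph{The remaining modes for $p=1$.}
Let $P$ be the projection onto the spherical harmonics on $\Sph^q$ of
degrees $1,\dots,\ell$, and put $\omega_1:=P\omega(s_1)$. Choose $Y$ so
that $j=-\zeta(s)\omega_1$, where
\[
 \zeta\in C_c^\infty((s_1,s_2)),\qquad0\le\zeta\le\tfrac14,\qquad
 \zeta=\tfrac14\text{ on }[2s_1,s_2/2].
\]
Equation \eqref{eq:linear} gives
$\|\partial_sP\omega\|\le c^{-1}\ell^2s(\|P\omega\|+\|\omega_1\|)$. We
can therefore fix $s_2<s_*$, independently of $s_1$, such that
$\|P\omega-\omega_1\|\le\frac12\|\omega_1\|$ on $[s_1,s_2]$. The norm of
$P\omega$ decreases afterwards, so $\|P\omega(s_*)\|\le2\|\omega_1\|$.
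Moreover,
\[
 -\overline{j(\omega+j)}
 =\zeta\bigl(\overline{\omega_1\omega}-\zeta\|\omega_1\|^2\bigr)
 \ge\tfrac14\zeta\|\omega_1\|^2.
\]
The coefficient of this expression in \eqref{eq:quadratic} is at least
$c/s$. These modes thus contribute at least
$c\log(s_2/(4s_1))\|P\omega(s_*)\|^2$. Taking $s_1$ small finishes the
proof.
\end{proof}

\section{The sharp inequality and its equality case}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Continue to assume \eqref{eq:counter}. Replace $T_{s_*}$ by the union of
$M$ and the collar from Lemma~\ref{lem:gain}. This is a replacement with
corners, and
\[
 d\mathcal R\ge2H_0(v_*-1)\,dA_{\Sigma_{s_*}}.
\]
For a test function $\phi$, let $\overline\phi$ be its mean on
$\Sigma_{s_*}$, and let $I$ be its Dirichlet energy on the fixed exterior
$\R^n\setminus T_{s_*}$. The Sobolev and trace inequalities give
\[
 \|\phi-\overline\phi\|^2+(\overline\phi-\phi_\infty)^2\le KI,
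\]
where $K$ is independent of $\Gamma$ and of the fill-in. Expanding $\phi$
about $\overline\phi$, we obtain
\begin{align*}
 \int\phi^2\,d\mathcal R
 &\ge2m_*\overline\phi^{\,2}
   -K|\overline\phi|\,\|v_*-\overline{v_*}\|\sqrt I
   -K\|v_*-1\|_\infty I\\
 &\ge\bigl(2m_*-K_1\|v_*-\overline{v_*}\|^2\bigr)\overline\phi^{\,2}
   -\tfrac14I
\end{align*}
far along the sequence. The constant $K_1$ is also independent of
$\Gamma$, so we may take $\Gamma=K_1$. Then
\[
 \tfrac12\int_N|d\phi|^2+\int\phi^2\,d\mathcal R
 \ge\tfrac14I+m_*\overline\phi^{\,2}\ge\kappa\phi_\infty^2
\]
for some $\kappa>0$, since $m_*>0$. This contradicts
Lemma~\ref{lem:corner}.

Thus no sequence satisfies \eqref{eq:counter}. For all sufficiently small
$s$, a spin fill-in of $\Sigma_s$ with $R_g\ge0$, $H_g>0$, and
$\int H_g\ge H_0(s)|\Sigma_s|$ must therefore have $H_g\equiv H_0(s)$.
Theorem~\ref{thm:tube} identifies it with $T_s$. This proves both the
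inequality and its equality case.
\end{proof}

\end{document}
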